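\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ql}{\overline{\Q}_{\ell}}
\newcommand{\Qp}{\overline{\Q}_{p}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fil}{\mathrm{Fil}\,}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\pr}{\mathrm{pr}}

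\title{Level structures on families of abelian varieties and L\"uck approximation in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove L\"uck's approximation conjecture for $\Sp_{2g}(\Z)$ over every field and in every degree: along any sequence of distinct torsion-free normal subgroups of finite index, the normalized Betti numbers converge to the $L^2$-Betti numbers. The proof rests on a bound for the cohomology of covers with level structure of an arbitrary variety that is quasi-finite over the moduli space of abelian varieties. The bound saves a power of a prime power $p^n$ dividing the level, with a constant independent of $p$ and of the coefficient field of characteristic different from $p$. It is obtained by reduction modulo $p$, where certain Hecke correspondences become graphs of Frobenius. We also give applications to Shimura varieties of Hodge type and to mapping class groups.
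\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a group which virtually has a finite classifying space, and let $\Gamma\supset\Delta_1\supset\Delta_2\supset\cdots$ be normal subgroups of finite index with trivial intersection. L\"uck's approximation theorem \cite{Lu94} says that $b_i(\Delta_\nu,\Q)/[\Gamma:\Delta_\nu]$ converges to the $L^2$-Betti number $b_i^{(2)}(\Gamma)$. The approximation conjecture in positive characteristic predicts the same limit when $\Q$ is replaced by any field (see \cite[\S 3]{Lu16}). Avramidi, Okun and Schreve \cite{AOS} showed that this fails for some right-angled Artin groups. For arithmetic groups the problem has remained open in general. There it asks whether torsion classes can make up a positive proportion of the cohomology modulo a prime $\ell$.

Two kinds of partial answers are known for the Siegel modular group $\Sp_{2g}(\Z)$, whose only non-zero $L^2$-Betti number lies in degree $g(g+1)/2$. The first concerns small degrees. Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} treat degree one for lattices of higher rank. Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} treat principal congruence subgroups in degrees below the rational rank, which here is $g$. The second concerns $\F_\ell$-coefficients in the tower of $\ell$-power level. In that case the limit is the rank of a module over an Iwasawa algebra (\cite{CE}, \cite{BLLS}), and this rank can be computed from Scholze's vanishing theorem for completed cohomology \cite{Sch}. When the level grows at primes other than $\ell$, there are the vanishing theorems of Caraiani and Scholze \cite{CS} and their generalizations (\cite{HL}, \cite{YZ}). These apply after localization at a generic ideal of a Hecke algebra, and they do not bound the size of the remaining part.

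In this article we settle the problem for $\Sp_{2g}(\Z)$.

\begin{thm}\label{main}
Let $g\geq 2$, $\Gamma=\Sp_{2g}(\Z)$ and $d=g(g+1)/2$. Let $(\Delta_\nu)$ be a sequence of pairwise distinct torsion-free normal subgroups of finite index in $\Gamma$. Then for every field $\F$
\[
\lim_{\nu\to\infty}\frac{\dim_{\F}H_i(\Delta_\nu,\F)}{[\Gamma:\Delta_\nu]}=
\begin{cases}
\prod_{j=1}^{g}|\zeta(1-2j)| & \text{if } i=d,\\
0&\text{if } i\neq d.
\end{cases}
\]
\end{thm}

The right hand side is $b_i^{(2)}(\Gamma)$. As $\Gamma$ has finitely many conjugacy classes of torsion elements, every normal chain with trivial intersection is eventually torsion-free, so the theorem applies to it. The sequence need not be nested. For instance, it may consist of the principal congruence subgroups of prime level. We make no claim about the order of the torsion in integral homology, or about subgroups such as $\Gamma_0(N)$.

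\medskip

Theorem \ref{main} is deduced from an estimate which has nothing to do with the group theory of $\Gamma$. Let $A\to U$ be an abelian scheme over a complex variety. We say that a finite \'etale cover $Y\to U$ \emph{has level $q$} if the fundamental group of each connected component of $Y$ acts on $A[q]$ by scalars. Any further cover of $Y$ then has level $q$ as well.

\begin{thm}\label{estimate}
Let $U$ be a complex variety of dimension $d$, and let $A\to U$ be a principally polarized abelian scheme whose classifying map is quasi-finite. There is a constant $C$, depending only on $A\to U$, with the following property. If $q$ is a power of a prime $p$, if $Y\to U$ is a cover of level $q$ and if $\F$ is a field of characteristic different from $p$, then
\[
\dim_\F H^{d+j}_c(Y,\F)\leq C\,\frac{\deg(Y/U)}{q^{j}}\qquad\text{for all } j\geq 0.
\]
\end{thm}

The variety $U$ need not be smooth or proper, and the cover need not be Galois or defined by congruence conditions. We use this freedom to treat Shimura varieties of Hodge type (Corollary \ref{hodge}) and mapping class groups (Corollary \ref{mcg}).

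\medskip

Here is the idea of the proof. On $Y$ we may divide $A$ by Lagrangian subgroups $C_L\subset A[q]$, where $L$ runs through a finite set depending only on $g$. The moduli points $x_0$ of $A$ and $x_L$ of $A/C_L$ define a map from $Y$ to a fixed product of projective spaces. Isogenies do not change the Hodge bundle in characteristic zero. Therefore the direct image of the constant sheaf along this map has complexity $O(\deg(Y/U))$ in the sense of Sawin, Forey, Fres\'an and Kowalski \cite{SFFK}, uniformly in $q$. The same is then true of its nearby cycles at $p$.

On the other hand, at every point of the special fiber there is an $L$ such that $x_0$ is the image of $x_L$ under the $q$-Frobenius. On the graph of Frobenius, a single bilinear equation cuts out $q$ parallel hyperplanes. Each of them can thus account for only one $q$-th of the complexity, and the weak Lefschetz theorem converts this into the bound of Theorem \ref{estimate}.

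The use of such isogenies to extract $p$-power roots comes from Scholze's anticanonical tower \cite[\S 3.2]{Sch}. The pointwise statement that we need is derived from Fargues's bound for the Hodge--Tate map \cite{Far}, which we sharpen slightly in order to include $p=2$. The passage from Euler characteristics to Betti numbers follows Katz \cite{Ka}. A related question, for the $\ell$-power tower of a fixed abelian variety, is studied in \cite{BSS} and \cite{RS}.

\medskip

Section 2 collects the facts on complexity and on the minimal compactification that we use. Section 3 proves Theorem \ref{estimate}. In Section 4 we bound the contribution of the boundary and deduce the approximation theorems.

\section{Preliminaries}

\subsection{Notation}

A variety is a reduced separated scheme of finite type over a field. A cover is a finite \'etale morphism of constant degree. We write $h^i$ and $h^i_c$ for the dimensions of cohomology and of compactly supported cohomology, $\chi$ and $\chi_c$ for the Euler characteristics, and $h^*=\sum_i h^i$. Over $\C$ we identify \'etale and singular cohomology.

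We use the middle perversity. Recall from \cite[\S 4.1]{BBD} that a perverse sheaf $P$ on an affine variety satisfies $H^i(P)=0$ for $i>0$ and $H^i_c(P)=0$ for $i<0$. Recall also that $f_!$ preserves perversity if $f$ is affine and quasi-finite.

For a semi-abelian scheme or a $p$-divisible group $G$ we denote by $\omega_G$ its module of invariant differentials. In characteristic $p$, the map $\Fr_q:\PP^m\to\PP^m$ raises the coordinates to the $q$-th power. Finally, $\Gamma(M)\subset\Sp_{2g}(\Z)$ is the principal congruence subgroup of level $M$, and $\HH_g$ is the Siegel upper half space.

\subsection{The complexity of a constructible complex}

Let $k$ be an algebraically closed field in which the prime $\ell$ is invertible. Linear forms on $\PP^n$ are called generic if their coefficients, taken in an algebraically closed extension $k'$ of $k$, are algebraically independent over $k$. Such forms cut out a generic flag
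\[
\PP^n_{k'}=Z_0\supset Z_1\supset\dots\supset Z_n\supset Z_{n+1}=\emptyset,
\]
where $Z_j$ has codimension $j$. For a constructible complex $P$ on $\PP^n_k$, the dimensions of the groups $H^i(Z_j,P)$ and $H^i_c(Z_j\setminus Z_{j+1},P)$ do not depend on the choice of the forms.

\begin{lem}[cf. \cite{Ka}]\label{katz}
Let $P$ be a perverse sheaf on $\PP^n_k$ with coefficients in $\F_\ell$ or $\Ql$. For $0\leq j\leq n$ we have
\[
h^{\pm j}(\PP^n,P)\leq h^*(Z_j,P)\leq\sum_{i=j}^{n}4^{i-j}\,|\chi(Z_i,P)|,
\]
and $h^{\pm j}(\PP^n,P)=0$ for $j>n$.
\end{lem}

\begin{proof}
Let $\iota$ be the inclusion of $Z_1$. The universal hyperplane is smooth over $\PP^n$. Relative purity, restricted to the geometric generic point of the dual projective space, therefore gives $\iota^!P\cong\iota^*P[-2]$ up to a Tate twist. It follows that $P_1=\iota^*P[-1]$ is perverse, and inductively that $P_j=P|_{Z_j}[-j]$ is perverse.

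The complement of $Z_1$ is affine. Hence the restriction map $H^i(P)\to H^{i+1}(P_1)$ is injective for $i<0$, and the Gysin map $H^{i-1}(P_1)\to H^i(P)$ is surjective for $i>0$. Iterating, we get $h^{\pm j}(P)\leq h^0(P_j)$ and the vanishing for $j>n$. We also get $\sum_{i\neq0}h^i(P)\leq 2h^*(P_1)$. Since $h^0(P)\leq|\chi(P)|+\sum_{i\neq 0}h^i(P)$, this gives
\[
h^*(P)\leq|\chi(P)|+4h^*(P_1).
\]
Applying the last inequality to $P_j,P_{j+1},\dots$ finishes the proof.
\end{proof}

\begin{defn}[{\cite[Definition 3.2]{SFFK}}]
The complexity of $P\in D^b_c(\PP^n_k,\Ql)$ is
\[
c(P)=\max_{0\leq j\leq n}h^*(Z_j,P).
\]
\end{defn}

It does not change under algebraically closed extensions of $k$.

\begin{thm}[{\cite[Theorems 5.2 and 6.15]{SFFK}}]\label{sawin}
There is a constant $b_n$, depending only on $n$, such that the following holds.
\begin{enumerate}
\item For $P,P'\in D^b_c(\PP^n_k,\Ql)$ we have $c(P\otimes P')\leq b_n\,c(P)\,c(P')$.
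\item If $P$ is perverse with simple constituents $P^{(1)},\dots,P^{(r)}$, listed with multiplicity, then $\sum_a c(P^{(a)})\leq b_n\,c(P)$.
\end{enumerate}
\end{thm}

If $D\subset\PP^n$ is the difference of two linear subspaces, then the constant sheaf on $D$, extended by zero, has complexity at most $2(n+1)$. So part (1) gives
\begin{equation}\label{linear}
|\chi_c(D,P)|\leq 2(n+1)\,b_n\,c(P).
\end{equation}
No genericity of $D$ is required here.

Now let $E$ be a finite extension of $\Q_p$, with $p\neq\ell$. The nearby cycles functor $R\Psi$ takes constructible complexes on the generic fiber of an $\OO_E$-scheme of finite type to constructible complexes on its geometric special fiber. It commutes with smooth pullback and proper pushforward, and it preserves perversity (see \cite[\S 4]{Il}). The complexity of a complex on $\PP^n_E$ means that of its base change to $\overline{E}$.

\begin{lem}\label{nearby}
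For $P\in D^b_c(\PP^n_E,\Ql)$, the nearby cycles with respect to $\PP^n_{\OO_E}$ satisfy $c(R\Psi P)\leq c(P)$.
\end{lem}

\begin{proof}
Let $B$ be the Grassmannian over $\OO_E$ of linear subspaces of codimension $j$. The universal subspace has a smooth projection $a$ to $\PP^n$ and a proper projection $b$ to $B$. Put $R=Rb_*a^*P$, so that $R\Psi R=Rb_*a^*R\Psi P$. Let $\eta$ and $\xi$ be geometric generic points of the generic and the special fiber of $B$. We must show that $(R\Psi R)_\xi$ has total dimension at most that of $R_\eta$.

The strict henselization $\OO_{B,\xi}^{sh}$ is a discrete valuation ring, and a uniformizer of $E$ is a uniformizer of it. Hence $\OO^{sh}_{B,\xi}\otimes_{\OO_E^{sh}}\overline{E}$ is a field containing the maximal tame extension of the fraction field of $\OO^{sh}_{B,\xi}$. Its absolute Galois group $I$ is therefore a pro-$p$ group. As $\ell\neq p$, we obtain
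\[
H^i((R\Psi R)_\xi)=H^i(R\Gamma(I,R_\eta))=H^i(R_\eta)^I,
\]
which proves the claim.
\end{proof}

\subsection{The minimal compactification}

Let $A_g$ be the coarse moduli scheme over $\Z$ of principally polarized abelian varieties of dimension $g$, and let $A_g^*$ be its minimal compactification.

\begin{thm}[{\cite[V.2]{FC}}]\label{fc}
There are Siegel modular forms $f_0,\dots,f_m$ over $\Z$, of some common weight $w>0$, which define a closed immersion $A_g^*\subset\PP^m_\Z$ with the following properties.
\begin{enumerate}
\item Let $\mathcal{A}$ be a semi-abelian scheme over a normal noetherian scheme $S$, which is a principally polarized abelian scheme over a dense open subset. Then the values of the $f_i$ on this subset extend to sections that generate $(\det\omega_{\mathcal{A}})^{\otimes w}$ on $S$.
\item For an algebraically closed field $k$, the set $A_g^*(k)$ is the set of isomorphism classes of principally polarized abelian varieties of dimension at most $g$, compatibly with automorphisms of $k$. If $S$ in (1) is the spectrum of a discrete valuation ring, then its geometric closed point is sent to the class of the abelian part of the special fiber of $\mathcal{A}$.
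\end{enumerate}
\end{thm}

We fix this embedding, and we write $[A]\in\PP^m$ for the moduli point of $A$.

\section{The cohomology of covers with level structure}

\subsection{Isogenies which reduce to Frobenius}

Let $\OO=\OO_{\C_p}$, with residue field $k=\overline{\F}_p$ and valuation normalized by $v(p)=1$. For a $p$-divisible group $G$ over $\OO$, consider the Hodge--Tate map
\[
\alpha_G:\Hom(G,\mu_{p^\infty})\to\omega_G,\qquad x\mapsto x^*(dT/T).
\]
For odd $p$ the next lemma follows from \cite{Far}, where the cokernel of the linearization is shown to be killed by $p^{1/(p-1)}$. We give a proof which also covers $p=2$.

\begin{lem}\label{ht}
The cokernel of the linearization $\Hom(G,\mu_{p^\infty})\otimes_{\Z_p}\OO\to\omega_G$ of $\alpha_G$ is killed by an element of valuation less than $1$.
\end{lem}

\begin{proof}
Let $A_{\inf}=W(\OO^\flat)$, with Frobenius $\varphi$, and let $\xi$ generate the kernel of $A_{\inf}\to\OO$. We use Dieudonn\'e theory over $\OO$ in the following form (\cite[\S 4]{ALB}, see also \cite[Theorem 17.5.2]{SW}). There is a fully faithful additive contravariant functor $G\mapsto(M(G),\varphi_M)$. Here $M=M(G)$ is a free $A_{\inf}$-module whose rank is the height of $G$, and $\varphi_M$ is an injective $\varphi$-linear endomorphism whose image contains $\varphi(\xi)M$. Moreover, functorially in $G$,
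\[
\omega_G=\Fil M/\xi M,\qquad\text{where }\Fil M=\varphi_M^{-1}(\varphi(\xi)M).
\]

Define the $\varphi^{-1}$-linear map $V:M\to M$ by $\varphi_M(Vy)=\varphi(\xi)y$. It is injective, also modulo $p$, and its image is $\Fil M$. The module $M(\mu_{p^\infty})$ has rank one and equals its $\Fil$. After changing $\xi$ by a unit, it has a generator $e$ with $Ve=e$.

Each $x\in\Hom(G,\mu_{p^\infty})$ gives a vector $M(x)(e)\in M$ which is fixed by $V$. Its class in $\omega_G$ is $\alpha_G(x)$, up to a unit independent of $x$. By full faithfulness, these vectors embed $\Hom(G,\mu_{p^\infty})/p$ into $\overline{M}=M/p$. Vectors fixed by $V$ which are independent over $\F_p$ are independent over $\OO^\flat$, as one sees by applying $V$ to a shortest relation. So they span a submodule $N\subset\overline{M}$ of full rank, and $VN=N$. Write
\[
Q=\overline{M}/N\cong\bigoplus_i\OO^\flat/(a_i),\qquad\text{so that}\qquad VQ=V\overline{M}/N\cong\bigoplus_i\OO^\flat/(a_i^{1/p}).
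\]
Let $t\in\OO^\flat$ be the reduction of $\xi$. Then $v(t)=1$ and $\OO^\flat/t=\OO/p$. We have $tQ\subset VQ$, and the reduction modulo $p$ of the cokernel in the lemma is $VQ/tQ$.

Put $\epsilon=\max_i v(a_i)$. The inclusion $tQ\subset VQ$ gives $\epsilon-1\leq\epsilon/p$, that is $\epsilon/p\leq1/(p-1)$. So $VQ$ is killed by an element of valuation less than $1$, unless $p=2$ and $\epsilon=2$. In that case let $r$ be the number of indices with $v(a_i)=2$. Then $VQ$ is an $\OO^\flat/t$-module, and $tQ$ contains a free $\OO^\flat/t$-module of rank $r$. Suppose that $VQ/tQ$ is not killed by an element of valuation less than $1$. Being finitely presented, it then has a free quotient of rank one. Thus $VQ$ contains a free submodule $Q'$ of rank $r+1$. Choose $b$ with $v(b)<1$ so close to $1$ that $bVQ$ is generated by $r$ elements. Its submodule $bQ'$ needs $r+1$ generators, which is impossible over a valuation ring.

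In all cases, the cokernel $R$ in the lemma satisfies $bR\subset pR$ for some $b\in\OO$ with $v(b)<1$. Nakayama's lemma, applied to $bR$, gives $bR=0$.
\end{proof}

We equip $\Z^{2g}$ with its standard symplectic form.

\begin{lem}\label{lagr}
There is a finite set $\Sigma$ of Lagrangian direct summands of $\Z^{2g}$ such that, for every field $\kappa$ and every $g$-dimensional subspace $W\subset\kappa^{2g}$, some $L\in\Sigma$ satisfies $L_\kappa\cap W=0$.
\end{lem}

\begin{proof}
Transversality to $L$ is an open condition on the Grassmannian over $\Z$, which is quasi-compact. So it suffices to find one $L$ for a given $W$. We argue by induction on $g$, the case $g=0$ being trivial. Some standard basis vector lies outside $W$, and some lies outside $W^\perp$. One of these, or their sum, is a primitive vector $e$ outside $W\cup W^\perp$. Then $W\cap e^\perp$ has dimension $g-1$ and embeds into $(e^\perp/\Z e)_\kappa$. Choose a Lagrangian direct summand of $e^\perp/\Z e$ transversal to it, and let $L$ be its preimage in $e^\perp$.
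\end{proof}

We fix $\Sigma$ from now on. Let $A$ be a principally polarized abelian variety over an algebraically closed field of characteristic zero, with a symplectic basis of $T_pA$, and let $q=p^n$. For $L\in\Sigma$, the image $C_L$ of $q^{-1}L$ in $A[q]$ is maximal isotropic. Hence $A_L=A/C_L$ is principally polarized.

\begin{prop}\label{frob}
Suppose that $A$ is defined over $\Qp$. Let $x_0,x_L\in\PP^m(k)$ be the reductions of $[A]$ and $[A_L]$. Then $x_0=\Fr_q(x_L)$ for some $L\in\Sigma$.
\end{prop}

\begin{proof}
The variety $A$, and each of the finitely many isogenous varieties used below, has a semi-abelian model over the ring of integers of a finite extension of $\Q_p$. We base change these models to $\OO$. Isogenies extend to flat quasi-finite homomorphisms between them.

Let $\mathcal{A}$ be the model of $A$, and let $G$ be the $p$-divisible group of its formal group. Then $\omega_G=\omega_{\mathcal{A}}$, and $T_pG$ is a direct summand of $T_pA$. By Cartier duality, restriction gives a surjection $\Hom(T_pA,\Z_p(1))\to\Hom(G,\mu_{p^\infty})$. Composing with $\alpha_G$ we get a map
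\[
\alpha:\Hom(T_pA,\Z_p(1))\to\omega_{\mathcal{A}},
\]
which is functorial for isogenies. Let $\Lambda$ be the $\OO$-span of its image. By Lemma \ref{ht} we have $b\,\omega_{\mathcal{A}}\subset\Lambda$ for some $b$ with $v(b)<1$. In particular $\Lambda$ is free of rank $g$.

The Weil pairing identifies the source of $\alpha$ with $\Z_p^{2g}$, and the annihilator $L^\perp$ of $L$ with $L\otimes\Z_p$. The kernel of the surjection $k^{2g}\to\Lambda\otimes k$ has dimension $g$. By Lemma \ref{lagr} and Nakayama's lemma, we can choose $L\in\Sigma$ such that $\alpha(L^\perp)$ spans $\Lambda$.

For $0\leq j\leq n$ let $A_j$ be the quotient of $A$ with Tate module $T_pA+p^{-j}(L\otimes\Z_p)$, and let $\mathcal{A}_j$ be its model. Thus $A_0=A$ and $A_n=A_L$. Pullback makes $\omega_j=\omega_{\mathcal{A}_j}$ a decreasing chain of lattices in $\omega_0$. Every element of $L^\perp$ extends to $T_pA_j$, so functoriality of $\alpha$ gives $\Lambda\subset\omega_j$. Therefore
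\[
p\,\omega_{j-1}\subset p\,\omega_0\subset(p/b)\Lambda\subset(p/b)\,\omega_j\qquad(1\leq j\leq n).
\]

Let $\psi_j:\mathcal{A}_j\to\mathcal{A}_{j-1}$ be the isogeny whose composite with $\mathcal{A}_{j-1}\to\mathcal{A}_j$ is multiplication by $p$. The displayed inclusion says that $\psi_j$ has zero differential on the special fiber. So there it factors through the relative Frobenius, whose kernel has order $p^g$. The kernel of $\psi_j$ is flat, separated and quasi-finite of generic order $p^g$, so its special fiber has order at most $p^g$. Hence $\psi_j$ reduces to the relative Frobenius followed by an isomorphism.

Let $B$ and $B_L$ be the abelian parts of the special fibers of $\mathcal{A}_0$ and $\mathcal{A}_n$, with principal polarizations $\lambda$ and $\lambda_L$. By the previous paragraph, $\psi=\psi_1\circ\dots\circ\psi_n$ induces a composite
\[
B_L\xrightarrow{\ F\ }B_L^{(q)}\xrightarrow{\ \iota\ }B,
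\]
where $F$ is the relative $q$-Frobenius and $\iota$ is an isomorphism. On the generic fiber, $\psi$ pulls back the polarization of $A$ to $q$ times that of $A_L$. Hence $F^*\iota^*\lambda=q\lambda_L=F^*\lambda_L^{(q)}$, and so $\iota^*\lambda=\lambda_L^{(q)}$. The claim now follows from Theorem \ref{fc}(2).
\end{proof}

\subsection{Perverse sheaves on graphs of Frobenius}

Let
\[
X=\PP^m\times\prod_{L\in\Sigma}\PP^m\subset\PP^s
\]
be the Segre embedding. We write the points of $X$ as $(x_0,(x_L)_L)$ and denote the first projection by $\pr_0$. The numbers $m$ and $s$ depend only on $g$. Over $k=\overline{\F}_p$, let $S_L\subset X$ be the closed subset where $x_0=\Fr_q(x_L)$.

\begin{prop}\label{saving}
Let $P$ be a perverse $\Ql$-sheaf on $\PP^s_k$ supported on $\bigcup_{L\in\Sigma}S_L$, and let $(Z_j)$ be a generic flag in $\PP^m$. Then
\[
|\chi(Z_j,R\pr_{0*}P)|\leq C_1\,\frac{c(P)}{q^{j}}\qquad(0\leq j\leq m),
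\]
where $C_1$ depends only on $g$.
\end{prop}

\begin{proof}
As $Z_j$ is the disjoint union of the sets $Z_i^\circ=Z_i\setminus Z_{i+1}$ for $j\leq i\leq m$, it is enough to prove such a bound for $\chi_c(\pr_0^{-1}Z_j^\circ,P)$. This number is additive in $P$. By Theorem \ref{sawin}(2) we may therefore assume that $P$ is simple. Its support is then irreducible, so it lies in a single $S_L$.

Let $\eta_0,\dots,\eta_j$ be generic linear forms on $\PP^m$. Let $\eta_i'$ be obtained from $\eta_i$ by taking the $q$-th roots of its coefficients. On the open subset of $X_{k'}$ where $\eta_0(x_0)\eta'_0(x_L)\neq0$, consider the functions
\[
t_i=\frac{\eta_i(x_0)}{\eta_0(x_0)},\qquad u_i=\frac{\eta_i'(x_L)}{\eta_0'(x_L)}\qquad(1\leq i\leq j).
\]
Let $D$ be the locus where $t_i=u_i$ for all $i$. It is defined by the vanishing of $j$ bilinear forms in $(x_0,x_L)$ and the non-vanishing of one more. So $D$ is the intersection of $X$ with a difference of two linear subspaces of $\PP^s$, and \eqref{linear} gives
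\[
|\chi_c(D,P)|\leq2(s+1)\,b_s\,c(P).
\]

On $S_L$ we have $t_i=u_i^q$. There the equation $t_i=u_i$ is equivalent to $t_i\in\F_q$. Hence $D\cap S_L$ is the disjoint union, over $\beta\in\F_q^{\,j}$, of the sets $S_L\cap\pr_0^{-1}Z(\beta)$, where
\[
Z(\beta)=\{\eta_0\neq0,\ \eta_1-\beta_1\eta_0=\dots=\eta_j-\beta_j\eta_0=0\}.
\]
For each $\beta$, the forms $\eta_0$ and $\eta_i-\beta_i\eta_0$ are again generic. Since $P$ is defined over $k$, all $q^j$ pieces make the same contribution, and
\[
\chi_c(D,P)=q^j\,\chi_c(\pr_0^{-1}Z_j^\circ,P).\qedhere
\]
\end{proof}

\subsection{The main estimate}

Let $A\to U$ be as in Theorem \ref{estimate}, of relative dimension $g$. Assume for the moment that $U$ is smooth, affine and connected. Let $Y\to U$ be a connected cover of level $q$.

Choose a point $y\in Y$ and a symplectic basis of $H_1(A_y,\Z)$. The subgroups $C_L\subset A_y[q]$ are invariant under monodromy, because it acts by scalars. They thus extend to subgroup schemes of $A_Y$, and we obtain principally polarized abelian schemes $A_L=A_Y/C_L$ over $Y$. By parallel transport, the subgroups $C_L$ in any other fiber also come from a symplectic basis. We get morphisms
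\[
\Pi=([A],([A_L])_L):Y\to X_\C\subset\PP^s_\C,\qquad\pi=\pr_0\circ\Pi:Y\to\PP^m_\C.
\]
Both are quasi-finite. Both are affine, since $Y$ is affine. In particular $\Pi_!\Ql[d]$ is perverse.

\begin{lem}\label{charzero}
We have $c(\Pi_!\Ql[d])\leq C_2\deg(Y/U)$, where $C_2$ depends only on $A\to U$.
\end{lem}

\begin{proof}
By Lemma \ref{katz} it suffices to show the following: for a general linear subspace $Z\subset\PP^s$ of codimension $j$, the number $\chi(\Pi^{-1}Z)/\deg(Y/U)$ depends only on $A\to U$ and $j$. Euler characteristics are multiplicative in covers. After pulling everything back along a fixed cover of $U$, we may thus assume that $A[3]$ is constant. (Connectedness of $Y$ plays no role in what follows.)

Fix a smooth projective compactification $\overline{U}$ of $U$ whose boundary $\partial U$ has simple normal crossings. The local monodromies of $A$ are now unipotent, so $A$ extends to a semi-abelian scheme $\mathcal{A}$ over $\overline{U}$ by \cite[V.6.7]{FC}. By Abhyankar's lemma, the normalization of $\overline{U}$ in $Y$ is toroidal. A toroidal resolution of it is a smooth compactification $\overline{Y}$ of $Y$ with normal crossings boundary $\partial Y$. It comes with a map $f:\overline{Y}\to\overline{U}$ such that
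\[
T_{\overline{Y}}(-\log\partial Y)=f^*T_{\overline{U}}(-\log\partial U).
\]

The $A_L$ also have unipotent local monodromies, so they extend to semi-abelian schemes $\mathcal{A}_L$ over $\overline{Y}$. The isogenies $A_Y\to A_L\to A_Y$ extend as well, by \cite[I.2.7]{FC}. Their composite is multiplication by $q$, which is invertible in $\C$. Hence $\omega_{\mathcal{A}_L}\cong f^*\omega_{\mathcal{A}}$. By Theorem \ref{fc}(1), the map $\Pi$ extends to $\overline{Y}$, and it pulls back the hyperplane class to $f^*H$, where
\[
H=(1+|\Sigma|)\,w\,c_1(\omega_{\mathcal{A}}).
\]
This class on $\overline{U}$ depends neither on $q$ nor on $Y$.

By Bertini's theorem, the preimage of $Z$ in $\overline{Y}$ is smooth of codimension $j$ and transversal to all boundary strata. Writing $\mathbf{c}$ for the total Chern class, the logarithmic Gauss--Bonnet formula gives
\[
\chi(\Pi^{-1}Z)=\deg(Y/U)\int_{\overline{U}}\mathbf{c}\bigl(T_{\overline{U}}(-\log\partial U)\bigr)\,\frac{H^j}{(1+H)^j}.\qedhere
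\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{estimate}]
Stratify $U$ by smooth connected affine varieties. The function $h^{d+j}_c$ is subadditive for stratifications, and the bound claimed for a stratum of dimension at most $d$ implies the one needed here. So we may assume that $U$ is smooth, affine and connected. We may also assume that $Y$ is connected. By the universal coefficient theorem it suffices to treat $\F=\F_\ell$ with $\ell\neq p$.

Choose an isomorphism $\C\cong\Qp$, and descend $Y$ and $\Pi$ to a finite extension $E$ of $\Q_p$. Put
\[
P=R\Psi(\Pi_!\Ql[d]).
\]
This is a perverse sheaf on $\PP^s_k$. By Lemmas \ref{nearby} and \ref{charzero} we have $c(P)\leq C_2\deg(Y/U)$.

The support of $P$ lies in the special fiber of the closure of $\Pi(Y)$ in $X_{\OO_E}$. This closure is flat over $\OO_E$, and $\Pi(Y)$ contains a dense open subset of it. So every $k$-point of its special fiber is the reduction of $\Pi(y)$ for some $y\in Y(\Qp)$. By Proposition \ref{frob}, the sheaf $P$ is supported on $\bigcup_LS_L$.

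For $R\in\{\Z_\ell,\F_\ell,\Ql\}$ put $\mathcal{F}_R=R\Psi(\pi_!R[d])$, a complex on $\PP^m_k$. Since $\pr_0$ is proper, $\mathcal{F}_{\Ql}=R\pr_{0*}P$. The complexes $\mathcal{F}_{\F_\ell}$ and $\mathcal{F}_{\Ql}$ both arise from $\mathcal{F}_{\Z_\ell}$ by extension of scalars, so they have the same Euler characteristic on each $Z_i$. Proposition \ref{saving} now gives
\[
|\chi(Z_i,\mathcal{F}_{\F_\ell})|\leq C_1C_2\deg(Y/U)\,q^{-i}.
\]
Finally, $\mathcal{F}_{\F_\ell}$ is perverse, and $H^j(\PP^m_k,\mathcal{F}_{\F_\ell})=H^{d+j}_c(Y,\F_\ell)$ by proper base change. Lemma \ref{katz} yields
\[
h_c^{d+j}(Y,\F_\ell)\leq4^{m+1}C_1C_2\deg(Y/U)\,q^{-j}.
\]
None of the constants depends on $p$, $q$, $\ell$ or $Y$.
\end{proof}

\section{L\"uck approximation over arbitrary fields}

For smooth varieties, Theorem \ref{estimate} and Poincar\'e duality control the ordinary cohomology below the middle degree. Above the middle degree we have to compare it with compactly supported cohomology.

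\subsection{The contribution of the boundary}

For a smooth complex variety $Y$ of pure dimension $d$ we put
\[
e(Y,\F)=\sum_{i\neq d}h^i(Y,\F).
\]
Note that
\begin{equation}\label{middle}
|h^d(Y,\F)-(-1)^d\chi(Y)|\leq e(Y,\F).
\end{equation}

\begin{lem}\label{boundary}
Let $U$ be smooth and connected of dimension $d$, and let $\overline{U}$ be a smooth compactification with simple normal crossings boundary. Let $Y\to U$ be a cover. Suppose that the local monodromy around each boundary divisor acts on the fiber of $Y$ with all orbits of length at least $r$. Then for every field $\F$
\[
e(Y,\F)\leq2\sum_{i>d}h^i_c(Y,\F)+C\,\frac{\deg(Y/U)}{r},
\]
where $C$ depends only on $U\subset\overline{U}$.
\end{lem}

\begin{proof}
Let $\mathbb{L}$ be the direct image on $U$ of the constant sheaf $\F$ on $Y$, and let $u:U\to\overline{U}$ be the inclusion. At a point lying on $a\geq1$ boundary divisors, the stalk of $Ru_*\mathbb{L}$ computes the cohomology of the local fundamental group $\Z^a$ with values in the fiber of $\mathbb{L}$. Let $\gamma$ be the first standard generator. The kernel and the cokernel of $\gamma-1$ both have dimension equal to the number of orbits of $\gamma$. So the stalk has total dimension at most $2^a\deg(Y/U)/r$.

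The cohomology sheaves of $Ru_*\mathbb{L}$ are locally constant on the boundary strata, and these strata have the homotopy type of finite complexes. Hence $h^*(\overline{U}\setminus U,Ru_*\mathbb{L})\leq C\deg(Y/U)/r$. This bounds the sum of the dimensions of the cokernels of the maps $H^i_c(Y,\F)\to H^i(Y,\F)$. We use this for $i>d$, and we use Poincar\'e duality for $i<d$.
\end{proof}

\begin{cor}\label{hodge}
In the situation of Theorem \ref{estimate}, assume that $U$ is smooth and connected and that $U\to A_{g,\C}$ is finite. Then, for covers $Y$ of level $q=p^n$ and fields $\F$ of characteristic different from $p$,
\[
\frac{h^i(Y,\F)}{\deg(Y/U)}=
\begin{cases}(-1)^d\chi(U)+O(1/q)&\text{if } i=d,\\ O(1/q)&\text{if } i\neq d.\end{cases}
\]
The implied constants depend only on $A\to U$.
\end{cor}

\begin{proof}
Fix $\overline{U}$ as in Lemma \ref{boundary}. Let $\gamma\in\Sp_{2g}(\Z)$ be the local monodromy of $A$ around a boundary divisor. It has infinite order. Otherwise $A$ would have potentially good reduction along the divisor, contradicting the valuative criterion of properness for $U\to A_{g,\C}$. So some power $\gamma^a$ equals $1+N$ with $N\neq0$ and $N^2=0$.

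Suppose that the local monodromy has an orbit of length $r$ on the fiber of $Y$. Then $\gamma^r$, and hence $1+rN$, is scalar modulo $q$. As $N$ kills a primitive vector, this forces $rN\equiv0\pmod q$. Thus $r$ is at least a fixed positive multiple of $q$. Now combine Theorem \ref{estimate}, Lemma \ref{boundary} and \eqref{middle}.
\end{proof}

The corollary applies to every connected Shimura variety of Hodge type of sufficiently small level, whether or not it is compact. In particular it applies to $\Gamma(M)\backslash\HH_g$ for $M\geq3$.

We will also need to descend along covers of bounded degree.

\begin{lem}\label{descent}
Let $Y'\to Y$ be a Galois cover of smooth connected varieties of dimension $d$, with group $G$. Then $e(Y,\F)\leq C\,e(Y',\F)$, where $C$ depends only on $d$ and $|G|$.
\end{lem}

\begin{proof}
For an $\F[G]$-module $V$ we have $\dim H^a(G,V)\leq|G|^a\dim V$. So the Hochschild--Serre spectral sequences bound $\sum_{i<d}h^i(Y)$ and $\sum_{i<d}h^i_c(Y)$ by a constant times the same sums for $Y'$. By Poincar\'e duality, these two sums add up to $e$.
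\end{proof}

\subsection{The Siegel modular group}

Let $g\geq2$, $\Gamma=\Sp_{2g}(\Z)$ and $d=g(g+1)/2$. For a torsion-free subgroup $\Delta$ of finite index, $Y_\Delta=\Delta\backslash\HH_g$ is a smooth variety of dimension $d$ and a classifying space for $\Delta$. By Harder's formula \cite{Ha},
\begin{equation}\label{harder}
(-1)^d\chi(Y_\Delta)=[\Gamma:\Delta]\prod_{j=1}^g|\zeta(1-2j)|.
\end{equation}

Theorem \ref{estimate} says nothing when the level grows only at the characteristic of $\F$. That case is known, and we recall how it follows from the literature.

\begin{prop}[\cite{Sch}, \cite{CE}, \cite{BLLS}]\label{known}
Let $\ell$ be a prime not dividing $M$. For $i>d$ we have
\[
\lim_{n\to\infty}\frac{h^i_c(Y_{\Gamma(\ell^nM)},\F_\ell)}{[\Gamma:\Gamma(\ell^nM)]}=0.
\]
\end{prop}

\begin{proof}
Let $K_n$ be the kernel of $\Sp_{2g}(\Z_\ell)\to\Sp_{2g}(\Z/\ell^n)$. The group $K_2$ is uniform, and $\Omega=\F_\ell[[K_2]]$ is a noetherian domain. Triangulate the Borel--Serre compactification of $Y_{\Gamma(\ell^2M)}$. The chains relative to the boundary give a bounded complex $C_\bullet$ of finite free $\Omega$-modules whose $K_n$-coinvariants compute the duals of the groups $H^i_c(Y_{\Gamma(\ell^nM)},\F_\ell)$. Thus $H_i(C_\bullet)$ is dual to the direct limit of these groups. This limit vanishes for $i>d$ by \cite[Corollary 4.2.2]{Sch}.

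By Harris's theorem (see \cite[\S 2]{BLLS}), $\dim(V_{K_n})/[K_2:K_n]$ tends to the rank of $V$ for every finitely generated $\Omega$-module $V$. Applying this to the cokernels of the differentials of $C_\bullet$ shows that $h^i_c(Y_{\Gamma(\ell^nM)},\F_\ell)/[K_2:K_n]$ tends to the rank of $H_i(C_\bullet)$.
\end{proof}

Let $\Delta\subset\Gamma$ be a normal subgroup of finite index. Its closure $\overline{\Delta}$ in $\prod_p\Sp_{2g}(\Z_p)$ is an open normal subgroup, and $\Delta=\Gamma\cap\overline{\Delta}$ by the congruence subgroup property \cite{BMS}. Let $q_p(\Delta)$ be the largest power of $p$ modulo which all elements of $\Delta$ are scalar.

\begin{lem}\label{normal}
For every $B$ there is an integer $M\geq1$ with the following property. If $q_p(\Delta)\leq B$, then $\overline{\Delta}$ contains the kernel of $\Sp_{2g}(\Z_p)\to\Sp_{2g}(\Z_p/M)$.
\end{lem}

\begin{proof}
Write $G_p=\Sp_{2g}(\Z_p)$. The closed normal subgroup $\overline{\Delta}\cap G_p$ of $G_p$ contains the commutators $[\gamma,\delta]$ for all $\gamma\in G_p$ and all $\delta$ in the image of $\Delta$ in $G_p$.

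Suppose that $p>\max(B,3)$. Then $\Delta$ is not central modulo $p$. As $\Sp_{2g}(\F_p)$ is quasisimple, the commutators above generate it. By Serre's lemma \cite{Se}, a closed subgroup of $G_p$ which surjects onto $\Sp_{2g}(\F_p)$ is all of $G_p$. So $G_p\subset\overline{\Delta}$.

Now fix one of the finitely many other primes, and a power $p^a>B$. The elements $\delta\in G_p$ which are not scalar modulo $p^a$ form a compact set, and this set meets the image of $\Delta$. For such a $\delta$, the subspace $(1-\mathrm{Ad}\,\delta)\mathfrak{sp}_{2g}(\Q_p)$ is non-zero. The adjoint representation is irreducible, so the conjugates of this subspace by suitable $h_1,\dots,h_r\in G_p$ span $\mathfrak{sp}_{2g}(\Q_p)$. The map
\[
G_p^{\,r}\to G_p,\qquad(\gamma_1,\dots,\gamma_r)\mapsto\prod_ih_i[\gamma_i,\delta]h_i^{-1}
\]
then sends the identity to the identity and is a submersion there. By the implicit function theorem with parameter $\delta$, its image contains a neighborhood of the identity which can be kept fixed when $\delta$ varies slightly. By compactness, $\overline{\Delta}\cap G_p$ contains an open subgroup depending only on $p$ and $B$.
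\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{middle} and \eqref{harder} we have to show that
\[
e(Y_{\Delta_\nu},\F)/[\Gamma:\Delta_\nu]\to0.
\]
It suffices to show that every subsequence has a further subsequence along which this holds. By Lemma \ref{descent}, it is also enough to prove it for the groups $\Delta_\nu\cap\Gamma(M')$, where $M'$ is any fixed integer. Let $\ell\geq0$ be the characteristic of $\F$.

Suppose first that the numbers $q_p(\Delta_\nu)$ with $p\neq\ell$ are unbounded. Along a subsequence there are primes $p_\nu\neq\ell$ such that $q_\nu=q_{p_\nu}(\Delta_\nu)$ tends to infinity. The cover $Y_{\Delta_\nu\cap\Gamma(3)}\to Y_{\Gamma(3)}$ has level $q_\nu$. Corollary \ref{hodge} gives the claim, since its constants do not depend on $p_\nu$.

Suppose now that these numbers are bounded. By Lemma \ref{normal}, only finitely many $\Delta$ have all $q_p(\Delta)$ below a given bound. As the $\Delta_\nu$ are distinct, we must have $\ell>0$ and $q_\ell(\Delta_\nu)\to\infty$. The same lemma gives an integer $M$ prime to $\ell$ such that each $\overline{\Delta}_\nu$ contains the principal congruence subgroup of level $M$ of $\prod_{p\neq\ell}\Sp_{2g}(\Z_p)$.

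Put $\Delta'_\nu=\Delta_\nu\cap\Gamma(\ell^2M)$. Then $\Gamma(\ell^2M)/\Delta'_\nu$ is an $\ell$-group. A symplectic scalar modulo $\ell^{n+1}$ has square $1$. If it is congruent to $1$ modulo $\ell^2$, it is therefore congruent to $1$ modulo $\ell^n$. Hence $\Delta'_\nu\subset\Gamma(\ell^{n_\nu}M)$ with $n_\nu\to\infty$. The regular representation of an $\ell$-group over $\F$ is a successive extension of trivial representations, so
\[
h^i_c(Y_{\Delta'_\nu},\F)\leq[\Gamma(\ell^{n_\nu}M):\Delta'_\nu]\cdot h^i_c(Y_{\Gamma(\ell^{n_\nu}M)},\F).
\]
By Proposition \ref{known}, the left hand side is $o([\Gamma:\Delta'_\nu])$ for $i>d$. The cover $Y_{\Delta'_\nu}\to Y_{\Gamma(\ell^2M)}$ has level $\ell^{n_\nu}$. As in the proof of Corollary \ref{hodge}, the lengths of the orbits of its local monodromies tend to infinity. Lemma \ref{boundary} finishes the proof.
\end{proof}

\subsection{Mapping class groups}

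Let $\Mod_g$ be the mapping class group of a closed oriented surface of genus $g\geq2$. We call a sequence of subgroups of finite index \emph{exhausting} if every subgroup of finite index contains all but finitely many of its members. In a range of low degrees, the vanishing in the next statement is proved in \cite{ABFG}, for more general sequences.

\begin{cor}\label{mcg}
For every exhausting sequence $(\Delta_\nu)$ in $\Mod_g$ we have, uniformly in the field $\F$,
\[
\lim_{\nu\to\infty}\frac{\dim_\F H_i(\Delta_\nu,\F)}{[\Mod_g:\Delta_\nu]}=
\begin{cases}|\zeta(1-2g)|/(2g-2)&\text{if } i=3g-3,\\0&\text{if } i\neq3g-3.\end{cases}
\]
\end{cor}

\begin{proof}
Let $U$ be the moduli space of curves of genus $g$ with symplectic level $3$ structure, and let $A$ be the universal Jacobian. The variety $U$ is smooth and aspherical of dimension $3g-3$, and the classifying map of $A$ is quasi-finite by Torelli's theorem. Let $\overline{U}$ be a toroidal resolution, with simple normal crossings boundary, of the normalization of the Deligne--Mumford compactification in $U$. The local monodromies around its boundary divisors are non-trivial multitwists, so they have infinite order in $\Mod_g$.

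Fix $n\geq1$. Since $\Mod_g$ is residually finite \cite{Gr}, it has a normal subgroup $\Delta$ of finite index modulo which each of these multitwists has order at least $2^n$. We may assume that $\Delta$ acts trivially on the homology of the surface modulo $6^n$. For large $\nu$ we have $\Delta_\nu\subset\Delta$, and the corresponding cover $Y_\nu\to U$ has both level $2^n$ and level $3^n$. For any field $\F$, Theorem \ref{estimate} applies to at least one of these levels. Together with Lemma \ref{boundary} it gives
\[
e(Y_\nu,\F)\leq C\deg(Y_\nu/U)/2^n,
\]
where $C$ depends only on $g$. We conclude by \eqref{middle} and the formula $\chi(\Mod_g)=\zeta(1-2g)/(2-2g)$ of Harer and Zagier \cite{HZ}.
\end{proof}

\end{document}
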